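\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\newcommand{\act}{\curvearrowright}
\newcommand{\ot}{\otimes}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Mean}{\operatorname*{Mean}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\tM}{\tilde M}
\newcommand{\tA}{\tilde A}
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\itshape}{\par\medskip}
\newcommand{\topic}[1]{\par\medskip\noindent\textbf{#1.}}
\newcommand{\step}[1]{\par\medskip\textit{Part #1.}}

\title[W$^*$-superrigidity for profinite actions]{W$^*$-superrigidity for profinite actions\\ of higher rank lattices\\ and other property (T) groups}
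\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be $\SL_n(\Z)$, $n\geq 3$, or more generally a property (T) group from a class which contains all lattices in semisimple groups over local fields without compact factors. We prove that for every free ergodic compact action $\Gamma\act X$, the II$_1$ factor $L^\infty X\rtimes\Gamma$ has a unique group measure space Cartan subalgebra, up to unitary conjugacy. It follows that every free ergodic profinite action of $\Gamma$ is virtually W$^*$-superrigid: a free ergodic action of an arbitrary countable group which produces the same factor is virtually conjugate to it. For these groups, this strengthens Ioana's orbit equivalence superrigidity theorem.
\end{abstract}
\maketitle

\section*{\S 0. Introduction.}

A free ergodic probability measure preserving action $\Gamma\act X$ of an infinite countable group gives rise to an orbit equivalence relation $\mathcal R_\Gamma$ and to a II$_1$ factor $M=L^\infty X\rtimes\Gamma$. The factor is the coarser invariant. Indeed, two actions are orbit equivalent exactly when some isomorphism of their factors matches the subalgebras $L^\infty X$ and $L^\infty Y$ ([FM]). A subalgebra of $M$ which appears as $L^\infty Y$ in a decomposition $M=L^\infty Y\rtimes\Lambda$, with $\Lambda\act Y$ free and ergodic, is called a \emph{group measure space Cartan subalgebra}. An action which can be recovered from $M$ alone is called \emph{W$^*$-superrigid}.

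A. Ioana proved in [I1] that a free ergodic \emph{profinite} action (an inverse limit of actions on finite sets) of a property (T) group is determined by $\mathcal R_\Gamma$, up to finite index. The basic examples are the actions $\SL_n(\Z)\act\SL_n(\Z_p)$, $n\geq3$. We show here that these actions are already determined by $M$.

Our results concern a class $\cC$ of infinite groups, defined in 1.5 by two conditions on boundary dynamics. By Proposition 5.1, it contains the lattices in semisimple groups over local fields without compact factors. It also contains the infinite finitely generated subgroups of $\GL_n(\overline\Q)$ which have no infinite abelian normal subgroup.

\begin{stmt}{Theorem A (W$^*$-superrigidity)}
Let $\Gamma\in\cC$ have property (T) and let $\Gamma\act X$ be a free ergodic profinite action. Let $\Lambda\act Y$ be any free ergodic probability measure preserving action of any countably infinite group, and let $t>0$.

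Then $L^\infty X\rtimes\Gamma\cong(L^\infty Y\rtimes\Lambda)^t$ if and only if the two actions are induced from conjugate actions of finite index subgroups $\Gamma_1\subset\Gamma$ and $\Lambda_1\subset\Lambda$ with $[\Gamma:\Gamma_1]=t[\Lambda:\Lambda_1]$.
\end{stmt}

This is the conclusion of Theorems A and 4.1 in [I1], with orbit equivalence weakened to isomorphism of factors. Some condition beyond property (T) is unavoidable: by an example of N. Ozawa and S. Popa, the statement is false for $\Z^n\rtimes\SL_n(\Z)$ (Remark 5.4).

Let us describe what was known. Ioana's cocycle superrigidity theorem was extended to compact actions by A. Furman ([Fu]). Versions for product groups and for irreducible lattices were obtained by D. Gaboriau, Ioana and R. Tucker-Drob ([GIT]) and by D. Drimbe, Ioana and J. Peterson ([DIP]). Such theorems give W$^*$-superrigidity once the Cartan subalgebra is known to be unique. This was achieved for hyperbolic property (T) groups, for $\mathbb F_2\times\mathbb F_2$ and for $\SL_2(\Z[1/p])$ ([CS], [GIT], [DIP]). The uniqueness theorems involved ([OP1], [CS], [PV2]) need weak amenability, which fails for $\SL_n(\Z)$, $n\geq3$. The uniqueness theorems for compact actions in [CP] and [I3] need unbounded cocycles into unitary representations, which property (T) forbids. Bernoulli and mixing Gaussian actions of icc property (T) groups are W$^*$-superrigid ([I2], [Bo]), by arguments based on mixing and malleability.

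The closest earlier result is due to R. Boutonnet, Ioana and Peterson ([BIP]). They introduced \emph{properly proximal} groups, which include $\SL_n(\Z)$, and showed that the associated crossed products have at most one \emph{weakly compact} Cartan subalgebra. This yields Theorem A when the unknown action $\Lambda\act Y$ is assumed to be weakly compact, or the unknown group $\Lambda$ is assumed to be properly proximal. We make no assumption on either. To our knowledge, no compact action of a lattice in a higher rank simple group was previously known to be virtually W$^*$-superrigid. The recent preprint [OA] treats the related rigidity problem for the group factors of property (T) lattices. We do not use it.

Theorem A follows from [I1] and the next result, which holds for all compact actions. A \emph{grading} of $M$ by a group $\Lambda$ is an orthogonal decomposition into subspaces $M_\lambda$ with $M_\lambda M_{\lambda'}\subset M_{\lambda\lambda'}$ (see 1.4). Every crossed product decomposition is a grading. We write $\prec_M$ for Popa's intertwining relation (see 1.3).

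\begin{stmt}{Theorem B (Uniqueness of the decomposition)}
Let $\Gamma\in\cC$ have property (T), let $\Gamma\act X$ be a free ergodic compact action, and put $M=L^\infty X\rtimes\Gamma$. If $(M_\lambda)_{\lambda\in\Lambda}$ is a grading of $M$ by a countable group and $M_e$ is amenable, then $M_e\prec_M L^\infty X$.

In particular, every group measure space Cartan subalgebra of $M$ is unitarily conjugate to $L^\infty X$.
\end{stmt}

Together with [Fu], Theorem B also gives compact actions of higher rank lattices which are W$^*$-superrigid with no finite index ambiguity (Theorem 4.1).

We now outline the proof of Theorem B. Put $A=L^\infty X$ and $R=M_e$. Following Popa and S. Vaes ([PV1]), we encode the grading in an embedding $\Delta:M\to M\ot L\Lambda$. For every $L\Lambda$-bimodule $\cK$, it turns $L^2M\ot\cK$ into an $M$-bimodule generated by $R$-central vectors. We look for $\cK$ such that this bimodule also contains a nonzero $A$-central vector which generates a tempered representation of $\Gamma$. A suitable tensor power then shows that $R\prec_MA$.

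Property (T) moves $\Delta(L\Gamma)$ into $L\Gamma\ot L\Lambda$, up to amplification. This produces an action of $\Gamma\times\Gamma$ on a corner of $\mathbb B(\ell^2\Gamma)\ot L\Lambda$. Let $\cD$ be its almost periodic part. The main step is to show that $\cD$ commutes with a nonzero projection of finite trace. We use a central state argument in the tradition of [Oz], [OP1] and [BIP] (see also [IPR]). We apply it in the \emph{first} leg of $M\ot L\Lambda$, so that it needs the boundary of $\Gamma$ and nothing about $\Lambda$. The bimodule $\cK$ is a relative tensor product over $\cD$. We do not know that $\cD$ is amenable, but only an amenable part of it enters the matrix coefficient of our vector, and this gives temperedness.

Section 1 contains preliminaries and Section 2 the intertwining criterion. Theorems B and A are proved in Sections 3 and 4. Examples are given in Section 5.

\section*{\S 1. Compact actions, gradings and the class $\cC$.}

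\noindent\emph{Conventions.} Von Neumann algebras have separable predual, and $\ot$ denotes the von Neumann algebra or Hilbert space tensor product. We write $E_Q$ for the trace preserving conditional expectation onto $Q$. We use that amenable (injective) tracial von Neumann algebras are hyperfinite ([Co]). A unitary representation, or a positive definite function, is \emph{tempered} if it is weakly contained in the regular representation. Given a measure preserving action $\Gamma\act(X,\mu)$, we put
$$A=L^\infty X,\qquad M=A\rtimes\Gamma,\qquad N=L\Gamma\subset M.$$
The canonical unitaries are $u_g$, and $\sigma_g(a)=u_gau_g^*$ for $a\in A$.

\topic{1.1. Compact actions} An ergodic action is \emph{compact} if it has the form $\Gamma\act K/K_0$, where $K$ is a compact metrizable group, $K_0$ is a closed subgroup, and $\Gamma$ acts through a homomorphism to $K$ with dense image. Ergodic profinite actions are compact ([I1], 6.1). Let $A_0\subset C(X)$ be the dense $*$-subalgebra of functions whose $K$-translates span a finite dimensional space.

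Fix a $K$-invariant metric $d$ on $X$ and put $f_{n,y}(x)=c_n\max\{0,\frac1n-d(x,y)\}$. By homogeneity we can choose $c_n>0$ so that $\int f_{n,y}^2\,d\mu(y)=1$. Note that $f_{n,y}(x)=f_{n,x}(y)$ and $\sigma_g(f_{n,y})=f_{n,gy}$.

\begin{stmt}{1.2. Lemma}
Let $\cA$ be a unital C$^*$-algebra containing $C(X)$ unitally, and define
$$\Pi_n(T)=\int_X f_{n,y}Tf_{n,y}\,d\mu(y),\qquad T\in\cA.$$
Then $\Pi_n$ is unital and completely positive. It commutes with $\Ad u$ whenever the unitary $u\in\cA$ implements some $\sigma_g$ on $C(X)$. Moreover, $\|a\Pi_n(T)-\Pi_n(T)a\|\to0$ for all $a\in C(X)$ and $T\in\cA$.
\end{stmt}

\emph{Proof.} Only the last assertion needs an argument. The commutator equals
$$\int_X\big((a-a(y))f_{n,y}Tf_{n,y}-f_{n,y}Tf_{n,y}(a-a(y))\big)\,d\mu(y).$$
By the Cauchy--Schwarz inequality, its norm is at most $2\|T\|\sup_{d(x,y)\leq1/n}|a(x)-a(y)|$. \hfill$\blacksquare$

\topic{1.3. Intertwining} Let $Q_1,Q_2$ be unital von Neumann subalgebras of a tracial von Neumann algebra $Q$, and let $\mathcal G$ be a group of unitaries generating $Q_1$. By Popa's theorem ([P2], Theorem 2.1 and Corollary 2.3; see also [V], Appendix C), the following are equivalent.
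\begin{itemize}
\item[(a)] There are finitely many $x_i,y_i\in Q$ with $\inf_{u\in\mathcal G}\sum_i\|E_{Q_2}(x_iuy_i)\|_2^2>0$.
\item[(b)] The $Q$-bimodule $L^2\langle Q,e_{Q_2}\rangle$ has a nonzero $Q_1$-central vector.
\item[(c)] There are $m\geq1$, a projection $q\in\mathbb M_m(Q_2)$, a normal unital $*$-homomorphism $\Theta:Q_1\to q\mathbb M_m(Q_2)q$ and a nonzero partial isometry $V\in\mathbb M_{1,m}(Q)q$ such that $xV=V\Theta(x)$ for all $x\in Q_1$.
\end{itemize}
In this case we write $Q_1\prec_QQ_2$. If $Q$ is a II$_1$ factor and $Q_1,Q_2$ are Cartan subalgebras, then $Q_1\prec_QQ_2$ implies that they are unitarily conjugate ([P1], Theorem A.1).

\topic{1.4. Gradings} A \emph{grading} of $M$ by a countable group $\Lambda$ is a family of pairwise orthogonal subspaces $M_\lambda\subset M$, with weakly dense span, such that $M_\lambda M_{\lambda'}\subset M_{\lambda\lambda'}$, $M_\lambda^*=M_{\lambda^{-1}}$, and $M_e$ is a unital von Neumann subalgebra. Let $v_\lambda\in L\Lambda$ be the canonical unitaries. The formula
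$$\Delta(x)=x\ot v_\lambda,\qquad x\in M_\lambda,$$
defines a trace preserving $*$-homomorphism on a weakly dense $*$-subalgebra. It therefore extends to a normal embedding $\Delta:M\to M\ot L\Lambda$. If $M=p(B\rtimes\Lambda)p$ for a projection $p\in B$, then $M_\lambda=pBv_\lambda p$ is a grading.

\topic{1.5. Definition} Let $S(\Gamma)$ be the C$^*$-algebra of all $f\in\ell^\infty\Gamma$ such that $f-f(\,\cdot\,h)\in c_0(\Gamma)$ for every $h\in\Gamma$. Call an open subset $O$ of a $\Gamma$-space \emph{thin} if the function $\sum_{g\in\Gamma}1_{gO}$ is bounded. A countably infinite group $\Gamma$ belongs to the \textbf{class $\cC$} if it satisfies the following two conditions.
\begin{itemize}
\item[(i)] No state on $S(\Gamma)$ is invariant under left translations.
\item[(ii)] There are a compact metrizable $\Gamma$-space $Z$ and $k\geq1$ with the following property. For every $\Gamma$-invariant Borel probability measure on the space of nonempty closed subsets $C\subset Z$, the set $C^k$ almost surely meets a thin open subset of $Z^k$.
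\end{itemize}
Here $\Gamma$ acts diagonally on $Z^k$. Condition (i) is proper proximality ([BIP], Theorem 4.3).

\section*{\S 2. A criterion for intertwining into $L^\infty X$.}

In this section $\Gamma\act X$ is a free ergodic compact action and $R\subset M$ is a unital von Neumann subalgebra. We say that an $M$-bimodule is \emph{$R$-generated} if the vectors $\zeta x$, with $\zeta$ an $R$-central vector and $x\in M$, span a dense subspace.

\begin{stmt}{2.1. Lemma}
Sub-bimodules and Connes tensor products of $R$-generated $M$-bimodules are $R$-generated.
\end{stmt}

\emph{Proof.} The orthogonal projection onto a sub-bimodule is bimodular, which gives the first assertion.

Let $\cH,\cH'$ be $R$-generated and let $\zeta\in\cH$ be $R$-central. Then $\langle\zeta x,\zeta\rangle=\tau(bx)$ for a positive $b\in L^1(R'\cap M)$. The vectors $\zeta1_{[0,n]}(b)$ are $R$-central, are bounded for the right action, and converge to $\zeta$. For such a bounded $R$-central vector $\zeta_0$, the map $\eta\mapsto\zeta_0\ot_M\eta$ is a bounded $R$-$M$-bimodular map $\cH'\to\cH\ot_M\cH'$. The ranges of these maps span a dense subspace, and the second assertion follows. \hfill$\blacksquare$

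\begin{stmt}{2.2. Proposition}
Assume that $\Gamma$ satisfies 1.5(ii). Let $\cH$ be an $R$-generated $M$-bimodule. Suppose that $\cH$ has a nonzero $A$-central vector $\xi$ such that $g\mapsto\langle u_g\xi u_g^*,\xi\rangle$ is tempered. Then $R\prec_MA$.
\end{stmt}

\emph{Proof.} A covariant representation $(\cV,\pi)$ of $(A,\Gamma)$ defines an $M$-bimodule $\cH(\cV)=\cV\ot\ell^2\Gamma$ by
$$(au_g)(\zeta\ot\delta_h)(bu_s)=a\sigma_{gh}(b)\pi_g\zeta\ot\delta_{ghs}.$$
We have $\cH(\cV)\ot_M\cH(\cV')\cong\cH(\cV\ot_A\cV')$, where $\ot_A$ is the fibrewise tensor product over $X$. Also, the map $a\ot\delta_g\ot\delta_h\mapsto au_ge_Au_g^*u_h$ identifies $\cH(L^2X\ot\ell^2\Gamma)$ with $L^2\langle M,e_A\rangle$.

Let $\cV\subset\cH$ be the closed span of the $A$-central vectors $au_g\xi u_g^*$, and let $\pi_g\zeta=u_g\zeta u_g^*$. Since the action is free, the spaces $\cV u_h$, $h\in\Gamma$, are pairwise orthogonal. Thus $\cH(\cV)$ is a sub-bimodule of $\cH$. Take $Z$ and $k$ as in 1.5(ii), and let $(\cV^{(k)},\pi^{(k)})$ be the $k$-th fibrewise tensor power of $(\cV,\pi)$. By Lemma 2.1, $\cH(\cV^{(k)})$ is $R$-generated. It suffices to construct a nonzero bounded map
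$$J:\cV^{(k)}\to L^2X\ot\ell^2\Gamma$$
which is $A$-linear and $\Gamma$-equivariant. Indeed, $J\ot1$ is then a nonzero bimodular map into $L^2\langle M,e_A\rangle$. It cannot vanish on all $R$-central vectors, so 1.3(b) holds.

Let $\cV_0$ be the closed span of $\pi(\Gamma)\xi$. For each finite dimensional invariant subspace $\mathcal F\subset A_0$, multiplication $\mathcal F\ot\cV_0\to\cV$ is a bounded intertwiner defined on a tempered representation. The ranges of these maps span a dense subspace, so $\pi$ is tempered.

By Arveson's theorem, $\pi$ extends from $C^*_r\Gamma$ to a unital completely positive map $C(Z)\rtimes_r\Gamma\to\mathbb B(\cV)$. Its restriction $\Omega_0$ to $C(Z)$ is equivariant, because $C^*_r\Gamma$ lies in the multiplicative domain. Let $\Omega$ be a point-ultraweak cluster point of the maps $\Pi_n\circ\Omega_0$. By Lemma 1.2, $\Omega$ is equivariant and its range commutes with $A$.

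Disintegrate $\cV=\int^\oplus\cV_x\,d\mu(x)$. By ergodicity $\cV_x\neq0$ for a.e. $x$. The map $\Omega$ disintegrates into unital completely positive maps $\Omega_x:C(Z)\to\mathbb B(\cV_x)$. Let $C_x\subset Z$ be the support of $\Omega_x$. Thus, for $f\geq0$, we have $\Omega_x(f)\neq0$ if and only if $f$ does not vanish identically on $C_x$. The map $x\mapsto C_x$ is measurable and equivariant, and takes values in the nonempty closed sets.

By 1.5(ii) and second countability, there is a thin open box $O_1\times\dots\times O_k$ which meets $C_x^k$ for all $x$ in a set of positive measure. Choose $f_i\in C(Z)$ with $0\leq f_i\leq1$ and $O_i=\{f_i>0\}$. Put $f=f_1\ot\dots\ot f_k$ and
$$T_x=\Omega_x^{\ot k}(f)=\Omega_x(f_1)\ot\dots\ot\Omega_x(f_k).$$
Then $T=(T_x)_x$ is a nonzero positive operator on $\cV^{(k)}$. Its conjugate by $\pi^{(k)}_g$ is the field $\Omega_x^{\ot k}(g\cdot f)$. By thinness there is a constant $c$ such that
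\begin{equation}\sum_{g\in\Gamma}\pi^{(k)}_gT\pi^{(k)*}_g\leq c.\tag{2.a}\end{equation}
Choose a bounded section $\zeta_0\in\cV^{(k)}$ with $\zeta_1=T^{1/2}\zeta_0\neq0$, and set
$$(J\zeta)(x,g)=\langle\zeta(x),(\pi^{(k)}_g\zeta_1)(x)\rangle.$$
By (2.a), $\|J\zeta\|^2\leq c\|\zeta_0\|_\infty^2\|\zeta\|^2$. The map $J$ is $A$-linear and equivariant, and $J\zeta_1\neq0$. \hfill$\blacksquare$

\section*{\S 3. Proof of uniqueness of the decomposition.}

We now prove Theorem B. Let $R=M_e$ and let $\Delta$ be as in 1.4. For $m\geq1$ to be chosen in Part 1, put
$$P=\mathbb M_m(\mathbb C)\ot L\Lambda,\qquad \tM=M\ot P,$$
with normalized traces $\tau$. We identify $v_\lambda$ with $1\ot v_\lambda\in P$, so that $\Delta$ is a unital embedding of $M$ into $\tM$.

\step{1} For a suitable $m$, there are a projection $q\in N\ot P$, a homomorphism $w:\Gamma\to\mathcal U(q(N\ot P)q)$ and a nonzero partial isometry $V\in\tM q$ such that
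\begin{equation}\Delta(u_g)V=Vw_g\quad(g\in\Gamma),\qquad q=\operatorname{supp}E_{N\ot P}(V^*V).\tag{3.a}\end{equation}

\emph{Proof of Part 1.} We play property (T) against relative compactness, as in [P1] (compare [I1], Theorem 6.9). Define $\phi_n:A\to A$ by
$$\phi_n(a)=\int_X\tau(af_{n,y}^2)f_{n,y}^2\,d\mu(y).$$
These maps are unital, completely positive, trace preserving and equivariant. As operators on $L^2X$ they are compact and converge strongly to $1$. They extend to unital trace preserving completely positive maps $\Phi_n$ of $M\ot L\Lambda$, given by $\Phi_n(au_g\ot b)=\phi_n(a)u_g\ot b$.

The positive definite functions $g\mapsto\tau(\Phi_n(\Delta(u_g))\Delta(u_g)^*)$ tend to $1$ pointwise, hence uniformly by property (T). Fix $n$ such that $\|\Phi_n(\Delta(u_g))\|_2\geq\frac12$ for all $g$. Choose orthonormal $a_1,\dots,a_l\in A$ such that $\phi_n$ has norm at most $\frac14$ on their orthogonal complement. Since $\Phi_n=\phi_n\ot1$ on $L^2X\ot L^2(N\ot L\Lambda)$, we obtain
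$$\sum_i\|E_{N\ot L\Lambda}((a_i^*\ot1)\Delta(u_g))\|_2^2\geq\tfrac1{16},\qquad g\in\Gamma.$$
Now 1.3(c) provides $m,q,w,V$, where we view the row $V$ as a square matrix. The projection $V^*V$ commutes with $w(\Gamma)$, hence so does the support of $E_{N\ot P}(V^*V)$. Cutting $q$ and $w$ by this support gives (3.a). \hfill$\square$

\medskip
We fix some notation for the rest of the proof. Let $\cB=\mathbb B(\ell^2\Gamma)\ot P$ act on $\ell^2\Gamma\ot L^2P$. Write $T_{s,k}\in P$ for the matrix entries of $T\in\cB$, and let $\Tr(T)=\sum_s\tau(T_{s,s})$. Define $\rho_h\in\cB$ by $\rho_h\delta_s=\delta_{sh^{-1}}$, so that $(\rho_hT\rho_h^*)_{s,k}=T_{sh,kh}$. We identify $N\ot P$ with $\rho(\Gamma)'\cap\cB$.

The usual representation of the crossed product gives a normal embedding
$$\tM\to A\ot\cB,\qquad y\mapsto\hat y=(y_x)_{x\in X}.$$
Here $y_x=y$ if $y\in N\ot P$, while for $a\in A$ the operator $a_x$ is multiplication by $s\mapsto a(sx)$. For all $y\in\tM$ we have
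\begin{equation}y_{hx}=\rho_hy_x\rho_h^*,\qquad\int_Xy_x\,d\mu(x)=E_{N\ot P}(y).\tag{3.b}\end{equation}

The elements $U_{g,h}=w_g\rho_h$ form a unitary representation of $\Gamma\times\Gamma$ in $q\cB q$. Let $\beta_{g,h}=\Ad U_{g,h}$. Let $\cD_0\subset q\cB q$ be the $*$-algebra of elements whose $\beta$-orbit spans a finite dimensional space. Denote by $\cD_1$ its norm closure and by $\cD$ its weak closure. The point-norm closure $G$ of $\beta(\Gamma\times\Gamma)$ in $\operatorname{Aut}(\cD_1)$ is a compact group. For a unitary $u\in\cD_1$, define a unital completely positive map of $q\cB q$ by
$$\Psi_u(T)=\int_G\gamma(u)T\gamma(u)^*\,d\gamma.$$
The integrand is norm continuous.

\step{2} The map $\Psi_u$ commutes with $\beta$. It maps $q(N\ot P)q$ into itself and preserves $\tau$ there. It induces a contraction of $L^2(q\cB q,\Tr)$ whose fixed vectors commute with $u$.

\smallskip
\emph{Proof of Part 2.} Invariance of Haar measure shows that $\Psi_u$ commutes with $\beta$. Hence it leaves invariant $q(N\ot P)q$, the fixed point algebra of the $\beta_{e,h}$. On $L^2(q\cB q)$ it is the average of a continuous family of unitaries over a measure of full support. By strict convexity, a fixed vector is fixed by each of them.

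It remains to show that $\tau$ is preserved. Let $\cB_1$ be the C$^*$-algebra of all $T\in\cB$ whose $\Ad\rho$-orbit is norm precompact. It contains $N\ot P$ and $\cD_1$. Using the invariant mean on almost periodic functions, extend $\tau$ to a state on $\cB_1$ by $\tau_1(T)=\Mean_h\tau(T_{h,h})$. For $T\in\cB_1$, precompactness implies that the series $\sum_s\|T_{sh,h}\|_2^2$ and $\sum_s\|T_{h,s^{-1}h}\|_2^2$ converge uniformly in $h$. Therefore
$$\tau_1(T^*T)=\sum_s\Mean_h\|T_{sh,h}\|_2^2=\sum_s\Mean_h\|T_{h,s^{-1}h}\|_2^2=\tau_1(TT^*).$$
So $\tau_1$ is a trace, and $\tau(\Psi_u(y))=\int_G\tau_1(\gamma(u)y\gamma(u)^*)\,d\gamma=\tau(y)$ for $y\in q(N\ot P)q$. \hfill$\square$

\step{3} There is a nonzero projection $r\in\cD'\cap q\cB q$ with $\Tr(r)<\infty$.

\smallskip
\emph{Proof of Part 3.} Suppose not. By taking spectral projections, we see that no nonzero vector of $L^2(q\cB q)$ commutes with $\cD$. By Part 2, the maps $\Psi_u$ have no common nonzero fixed vector.

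Let $\mathcal S$ be the convex hull of the semigroup generated by the $\Psi_u$. Given a finite tuple of vectors in $L^2(q\cB q)$, the element of least norm in the closure of its $\mathcal S$-orbit is fixed by $\mathcal S$, so it is zero. Thus some net in $\mathcal S$ converges strongly to $0$ on $L^2(q\cB q)$. Let $\Psi:q\cB q\to q\cB q$ be a point-ultraweak cluster point of this net. It is unital, completely positive, commutes with $\beta$, and preserves $\tau$ on $q(N\ot P)q$. It vanishes on the square integrable elements of $q\cB q$, hence on their norm closure.

Let $\mathcal J\subset A\ot\cB$ be the norm closure of the ideal of square integrable elements. Let $\cA$ be the C$^*$-algebra of all $T\in A\ot\cB$ such that
$$(T_{hx}-\rho_hT_x\rho_h^*)_{x\in X}\in\mathcal J\quad\text{for every }h\in\Gamma.$$
In this part we identify $y\in\tM$ with $\hat y$. Then $\tM\subset\cA$ by (3.b). The algebra $\cA$ also contains $S(\Gamma)$, viewed as constant fields of diagonal operators, because $c_0(\Gamma)\subset\mathcal J$.

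For $T\in\cA$, put $T^\flat=\int_X(V^*TV)_x\,d\mu(x)\in q\cB q$. Then $T^\flat-\rho_hT^\flat\rho_h^*$ is a norm limit of square integrable elements. Hence $\Psi(T^\flat)$ commutes with $\rho(\Gamma)$, and so belongs to $q(N\ot P)q$. We can therefore define a positive functional on $\cA$ by
$$\psi_0(T)=\tau(\Psi(T^\flat)).$$
By (3.a), $(\Delta(u_g)T\Delta(u_g)^*)^\flat=w_gT^\flat w_g^*$, so $\psi_0$ is invariant under $\Ad\Delta(u_g)$. By (3.b), $\psi_0(y)=\tau(V^*yV)$ for $y\in\tM$.

Apply Lemma 1.2 to $\Delta(C(X))\subset\cA$, and let $\psi$ be a weak$^*$ cluster point of $\psi_0\circ\Pi_n$. Then $\psi(1)=\tau(V^*V)>0$, and $\psi$ is central for $\Delta(C(X))$ and for all $\Delta(u_g)$. Since $\Pi_n$ preserves $\tM$ and its trace, $\psi\leq\tau$ on $\tM$. By the Cauchy--Schwarz inequality,
\begin{equation}|\psi(Ty)|,\ |\psi(yT)|\leq\|T\|\,\|y\|_2,\qquad T\in\cA,\ y\in\tM.\tag{3.c}\end{equation}
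It follows that $\psi$ is $\Delta(M)$-central.

Now let $T\in\cA$ commute with $1\ot P$, and let $b\in M_\lambda$. Then
$$\psi(T(b\ot1))=\psi\big(T(1\ot v_\lambda^*)\Delta(b)\big)=\psi\big(\Delta(b)T(1\ot v_\lambda^*)\big)=\psi((b\ot1)T).$$
By (3.c) this identity extends to all $b\in M$. Take $b=u_g$ and $T=f(u_g^*\ot1)$ with $f\in S(\Gamma)$. We find that $\psi$ is left invariant on $S(\Gamma)$, contradicting 1.5(i). \hfill$\square$

\medskip
Let $e_0\in\cB$ be the projection onto $\delta_e\ot L^2P$. From now on we identify $P$ with $e_0\cB e_0$, so that $\tM$ is a corner of $M\ot\cB$. This copy of $\tM$ is to be distinguished from the copy formed by the elements $\hat y\in A\ot\cB\subset M\ot\cB$.

\step{4} We can choose $r$ in Part 3 so that there is a nonzero $W\in(1\ot r)(N\ot\cB)(1\ot e_0)$ with $W=Wq$ and
\begin{equation}Ww_gW^*=\sum_{h\in\Gamma}u_h\ot rU_{g,h}r,\qquad g\in\Gamma,\tag{3.d}\end{equation}
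\begin{equation}Wy=\hat yW\quad\text{whenever }y\in\tM\text{ and }\hat y\in A\ot\cD.\tag{3.e}\end{equation}

\emph{Proof of Part 4.} Consider $b=\sum_h\rho_h^*r\rho_h$ in the extended positive cone of $\cB$. It is $\Ad\rho$-invariant, so it is affiliated with $N\ot P$, and $\tau(b)=\Tr(r)<\infty$. Hence its spectral projections $z_n=1_{[0,n]}(b)$ increase to $1$. They commute with $\rho(\Gamma)$. They also commute with $\cD$, since every summand of $b$ does. For large $n$, the element $z_nrz_n\in\cD'\cap q\cB q$ is nonzero, and $\sum_h\rho_h^*z_nrz_n\rho_h\leq n$. Replace $r$ by a nonzero spectral projection $1_{[\varepsilon,1]}(z_nrz_n)$. Then $b$ becomes bounded.

Define $W:\ell^2\Gamma\ot L^2P\to\ell^2\Gamma\ot(\ell^2\Gamma\ot L^2P)$ by
$$W\xi=\sum_h\delta_h\ot r\rho_h\xi.$$
Then $W^*W=b$, so $W$ is bounded and nonzero. Also $W=Wq$ and $W\rho_s=(\rho_s\ot1)W$. The last relation says that $W\in(1\ot r)(N\ot\cB)(1\ot e_0)$. The $(h,k)$ entry of $Ww_gW^*$ is $rU_{g,hk^{-1}}r$, which proves (3.d).

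To check (3.e), represent the first leg $M$ faithfully on $L^2X\ot\ell^2\Gamma$, as above. Then $y$ acts as the field $y_x$, the element $W$ as a constant field, and $\hat y$ as the field $\bigoplus_hy_{hx}$. By (3.b), and since $r$ commutes with $y_{hx}\in\cD$, we have $r\rho_hy_x=y_{hx}r\rho_h$. This is (3.e). \hfill$\square$

\medskip
The algebra $P_1=r\cB r$ is finite, with trace $\Tr$. Put $D=\cD r\subset P_1$.

\step{5} There is an amenable unital von Neumann subalgebra $F\subset D$ which contains $E_D(rU_{g,h}r)$ for all $g,h\in\Gamma$.

\smallskip
\emph{Proof of Part 5.} Let $z_0$ be the central projection of $\cD$ for which $T\mapsto Tr$ is an isomorphism $\cD z_0\to D$. Fix $g,h$, abbreviate $\beta_{g,h}$ to $\beta$, and write $E_D(rU_{g,h}r)=br$ with $b\in\cD z_0$. For $T\in\cD$ we have $(rU_{g,h}r)(Tr)=(\beta(T)r)(rU_{g,h}r)$. Applying $E_D$ gives $bT=\beta(T)b$.

It follows that $b^*b$ and $bb^*$ are central in $\cD$. Let $b=v|b|$ be the polar decomposition. The projections $v^*v$ and $vv^*$ are central and equivalent, so they are equal, say to $z$. Moreover $vT=\beta(T)v$. Thus $s_{g,h}=(v+q-z)r$ is a unitary of $D$ such that $br=s_{g,h}|b|r$ and
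\begin{equation}(\Ad s_{g,h})^{\pm1}(Tr)=\big(\beta^{\pm1}(T)z+T(q-z)\big)r,\qquad T\in\cD.\tag{3.f}\end{equation}
Let $\mathcal G$ be the countable group generated by the $s_{g,h}$, and let $F$ be generated by $\mathcal G$ and the center $\mathcal Z(D)$. Then $F$ contains every $E_D(rU_{g,h}r)$.

If $\mathcal F\subset\cD_0$ is a finite dimensional $(\Gamma\times\Gamma)$-invariant subspace, then by (3.f) the $\mathcal Z(D)$-module spanned by $\mathcal Fr$ is $\Ad\mathcal G$-invariant. Hence so is the finitely generated $\mathcal Z(F)$-module spanned by $E_F(\mathcal Fr)$. Countably many of these modules span a dense subspace of $L^2F$.

Consider the central decomposition $F=\int^\oplus F_\omega\,d\omega$. For a.e. $\omega$, the space $L^2F_\omega$ is therefore spanned by finite dimensional $\Ad\mathcal G$-invariant subspaces. So the closure of $\Ad\mathcal G$ in $\operatorname{Aut}(F_\omega)$ is compact. It acts ergodically, because $\mathcal G$ generates the factor $F_\omega$. By the theorem of H\o egh-Krohn, Landstad and St\o rmer ([HLS]), a von Neumann algebra with an ergodic action of a compact group is injective. Thus a.e. $F_\omega$ is injective, and so is $F$ ([Co]). \hfill$\square$

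\medskip
For a unital von Neumann subalgebra $Q\subset P_1$, consider the $\cB$-bimodule and the $P$-bimodule
$$\tilde\cK_Q=L^2(\cB)r\ot_QrL^2(\cB),\qquad\cK_Q=e_0\tilde\cK_Qe_0.$$
The vector $\zeta_Q=1\ot(r\ot_Qr)$ of the $(M\ot\cB)$-bimodule $L^2M\ot\tilde\cK_Q$ satisfies
\begin{equation}\langle T\zeta_QT^*,\zeta_Q\rangle=\|E_{M\ot Q}(T)\|_2^2,\qquad T\in M\ot P_1.\tag{3.g}\end{equation}
Put $\eta_Q=W^*\zeta_QW\in q(L^2N\ot\cK_Q)q$. By (3.d) and (3.g),
\begin{equation}\varphi_Q(g):=\langle w_g\eta_Qw_g^*,\eta_Q\rangle=\sum_h\|E_Q(rU_{g,h}r)\|_2^2.\tag{3.h}\end{equation}

\step{6} The positive definite function $\varphi_D$ is tempered.

\smallskip
\emph{Proof of Part 6.} By Part 5 and (3.h), $\varphi_D=\varphi_F$. Choose increasing finite dimensional unital subalgebras $Q_n$ generating $F$. Then $\varphi_{Q_n}\to\varphi_F$ pointwise. Each $\cK_{Q_n}$ embeds into a multiple of the coarse $P$-bimodule $\cK=L^2P\ot L^2P$. It is therefore enough to show that the representation $\xi\mapsto w_g\xi w_g^*$ on $q(L^2N\ot\cK)q$ is tempered.

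On this space, $\|V\xi\|^2=\langle E_{N\ot P}(V^*V)\xi,\xi\rangle$. So by (3.a), the map $\xi\mapsto V\xi$ is an injective intertwiner into the representation
\begin{equation}\xi\mapsto\Delta(u_g)\xi w_g^*\quad\text{on }(L^2M\ot\cK)q.\tag{3.i}\end{equation}
View $L^2M\ot\cK$ as an $M$-$\tM$-bimodule, with $M$ acting on the left through $\Delta$. It is generated by the vectors $\xi=1\ot(c\ot v_\lambda)\ot1$, where $c\in\mathbb M_m(\mathbb C)$, $\|c\|_2=1$ and $\lambda\in\Lambda$. By checking on homogeneous $b$, we see that
$$\langle\Delta(b)\xi y,\xi\rangle=\tau((E_R(b)\ot1)y),\qquad b\in M,\ y\in\tM.$$
So each such $\xi$ generates a copy of $L^2M\ot_RL^2\tM$. Since $R$ is amenable, this bimodule is weakly contained in the coarse bimodule $L^2M\ot L^2\tM$. Left multiplication by the $u_g$ on $L^2M$ is a multiple of the regular representation. By Fell's absorption principle, (3.i) is tempered. \hfill$\square$

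\medskip
Let $\cH=L^2M\ot\cK_D$. It is an $\tM$-bimodule, hence an $M$-bimodule through $\Delta$.

\step{7} The $M$-bimodule $\cH$ satisfies the hypotheses of Proposition 2.2.

\smallskip
\emph{Proof of Part 7.} The vectors $1\ot\zeta$, $\zeta\in\cK_D$, are $R$-central. For $b\in M_\lambda$ we have $(1\ot\zeta)\Delta(b)=b\ot\zeta v_\lambda$. Hence $\cH$ is $R$-generated.

Put $\eta=V\eta_DV^*\in\cH$. By (3.g), $\|\eta\|=\|E_{M\ot D}(WV^*VW^*)\|_2$. The positive element $WV^*VW^*$ has expectation $WE_{N\ot P}(V^*V)W^*$ onto $N\ot P_1$. This is nonzero by (3.a), because $W=Wq\neq0$. Thus $\eta\neq0$. By (3.a) and Part 6, $\eta$ generates a tempered representation under $\Ad\Delta(u_g)$.

Let $\tA_0\subset\tM$ be the $*$-algebra of elements whose $\Ad\Delta(u_g)$-orbit spans a finite dimensional space, and let $\tA$ be its weak closure. Then $\tA$ contains $\Delta(A)$ and $p=VV^*$. Let $c\in\tA_0$, $a\in A_0$ and $y=V^*cV$. By (3.a) and (3.b),
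$$\beta_{g,h}\Big(\int_Xa(x)y_x\,d\mu(x)\Big)=\int_Xa(h^{-1}x)\big(V^*\Delta(u_g)c\Delta(u_g)^*V\big)_x\,d\mu(x).$$
So $\int a(x)y_x\,d\mu(x)\in\cD_0$. Since $A_0$ is weakly dense in $A$, we get $\hat y\in A\ot\cD$. By normality this remains true for all $c\in\tA$.

The vector $\zeta_D$ commutes with $A\ot\cD$. For $c\in p\tA p$ and $y=V^*cV$, we apply (3.e) to $y$ and $y^*$ and obtain
$$c\eta=VW^*\hat y\,\zeta_DWV^*=VW^*\zeta_D\,\hat yWV^*=\eta c.$$
Thus $\eta=p\eta p$ is $p\tA p$-central.

Let $z$ be the spectral projection, for the interval $[\frac1l,1]$, of the center valued trace of $p$ in $\tA$. Take $l$ so large that $z\eta\neq0$. There are partial isometries $c_1=zp,c_2,\dots,c_l\in\tA$ with $c_i^*c_i\leq p$ and $\sum_ic_ic_i^*=z$. Put $\eta'=\sum_ic_i\eta c_i^*$. For $c\in\tA$,
$$c\eta'=\sum_{i,j}c_j(c_j^*cc_i)\eta c_i^*=\sum_{i,j}c_j\eta(c_j^*cc_i)c_i^*=\eta'c.$$
Since $pc_i=0$ for $i\geq2$, we also have $\langle\eta',\eta\rangle=\|z\eta\|^2>0$.

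Consequently the orthogonal projection $\xi$ of $\eta$ onto the $\Delta(A)$-central vectors is nonzero. This projection commutes with $\Ad\Delta(u_g)$, so $\xi$ generates a tempered representation. \hfill$\square$

\medskip
Proposition 2.2 now gives $R\prec_MA$. If $M=B\rtimes\Lambda$ with $B$ a Cartan subalgebra, then $B\prec_MA$ by 1.4, and $B$ is unitarily conjugate to $A$ by 1.3. This proves Theorem B. \hfill$\blacksquare$

\section*{\S 4. Proof of W$^*$-superrigidity.}

We use Ioana's theorem in the following form ([I1], Theorem 4.1). Let $\Gamma\act X$ be a free ergodic profinite action of an infinite property (T) group, and let $\Lambda\act Y$ be a free ergodic probability measure preserving action with $\mathcal R_\Gamma\cong\mathcal R_\Lambda^t$. Then the two actions are induced from conjugate actions of finite index subgroups $\Gamma_1,\Lambda_1$, and $t=[\Gamma:\Gamma_1]/[\Lambda:\Lambda_1]$.

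\medskip
\emph{Proof of Theorem A.} Suppose that $M\cong(L^\infty Y\rtimes\Lambda)^t$. Choose an integer $l\geq t$. Let $\Lambda'=\Lambda\times\Z/l\Z$ act on $Y'=Y\times\Z/l\Z$, and put $B=L^\infty Y'$. We can identify $M$ with $p(B\rtimes\Lambda')p$, where $p\in B$ is a projection of trace $t/l$. Then $Bp$ is a Cartan subalgebra of $M$, with equivalence relation $\mathcal R_\Lambda^t$. It is also the component $M_e$ of a grading by $\Lambda'$. By Theorem B and 1.3, $Bp$ is unitarily conjugate to $A$. Hence $\mathcal R_\Gamma\cong\mathcal R_\Lambda^t$ by [FM], and Ioana's theorem applies.

Conversely, inducing an action from a subgroup of index $j$ amplifies its crossed product by $j$. This gives the other implication. \hfill$\blacksquare$

\begin{stmt}{4.1. Theorem}
Let $\Gamma\in\cC$ be a property (T) group without nontrivial finite normal subgroups. Suppose that $\Gamma$ is a dense subgroup of a connected, simply connected compact Lie group $K$. If $\Lambda\act Y$ is a free ergodic probability measure preserving action with $L^\infty Y\rtimes\Lambda\cong L^\infty K\rtimes\Gamma$, then $\Lambda\act Y$ is conjugate to the translation action $\Gamma\act K$.
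\end{stmt}

\emph{Proof.} By Theorem B and [FM], there is an orbit equivalence $\theta:K\to Y$. By Furman's theorem ([Fu], Theorem 5.21), every cocycle for $\Gamma\act K$ with values in a countable group is cohomologous to a homomorphism. So there are a measurable map $\phi:K\to\Lambda$ and a homomorphism $\delta:\Gamma\to\Lambda$ such that $\theta'(x)=\phi(x)\theta(x)$ satisfies $\theta'(gx)=\delta(g)\theta'(x)$.

The map $\theta'$ is injective and measure preserving on each level set of $\phi$. By freeness, the translates of a level set under $\ker\delta$ are essentially disjoint. Hence $\ker\delta$ is finite, and therefore trivial. If $\theta'(x)=\theta'(x')$, then $x'=gx$ for some $g$, and $\delta(g)$ fixes $\theta'(x)$, so $g=e$. Thus $\theta'$ is essentially injective, hence an isomorphism of probability spaces. It is an orbit equivalence, so $\delta$ is onto by freeness. \hfill$\blacksquare$

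\section*{\S 5. Applications.}

It remains to exhibit groups in $\cC$. The proper proximality of lattices, and the idea behind Step 2 below, come from [BIP]. Case (c) relies on the recent preprint [OTY], which is not used elsewhere in this paper.

\begin{stmt}{5.1. Proposition}
The following countably infinite groups belong to $\cC$.
\begin{itemize}
\item[(a)] Lattices in finite products $\prod_i\mathbf G_i(k_i)$, where $k_i$ is a local field and $\mathbf G_i$ is a connected, almost $k_i$-simple, $k_i$-isotropic algebraic group.
\item[(b)] Finitely generated subgroups of $\GL_n(\overline\Q)$ with no infinite abelian normal subgroup.
\item[(c)] Acylindrically hyperbolic groups.
\end{itemize}
\end{stmt}

\emph{Proof.} In Steps 1--3 we assume that $\Gamma$ has a homomorphism to a finite product $\prod_i\mathbf G_i(k_i)$ of connected almost simple groups over local fields, with finite kernel, discrete image and Zariski dense projections. By the Borel density theorem this covers (a). We may discard the factors in which $\Gamma$ is bounded. Fix nontrivial $k_i$-irreducible representations $V_i$ of $\mathbf G_i$, of dimensions $d_i$. The resulting map $\Gamma\to\prod_i\PGL(V_i)$ is proper. Let $Y$ be the disjoint union of the Grassmannians $\operatorname{Gr}_l(V_i)$, $0<l<d_i$.

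\smallskip
\emph{Step 1. There is no $\Gamma$-invariant probability measure on $Y$.} This is Furstenberg's classical argument (see [Z], Section 3.2). Let $\nu$ be an invariant probability measure on $\operatorname{Gr}_l(V_i)\subset\mathbb P(\bigwedge^lV_i)$. Choose a subspace $L$ of least dimension with $\nu(\mathbb P(L))>0$. Distinct translates of $\mathbb P(L)$ meet in null sets, so there are finitely many of them. By Zariski density and connectedness, $L$ is $\mathbf G_i$-invariant.

The restriction of $\nu$ to $\mathbb P(L)$ vanishes on proper subspaces. By Furstenberg's lemma, $\Gamma$ is bounded in $\PGL(L)$. Since $\Gamma$ is unbounded in $\mathbf G_i(k_i)$, the map $\mathbf G_i\to\PGL(L)$ has infinite kernel, so it is trivial. Then $\mathbf G_i$ fixes a point of $\operatorname{Gr}_l(V_i)$, contradicting irreducibility.

\smallskip
\emph{Step 2. Condition 1.5(i).} Using the Cartan decomposition of a lift of $g$ to $\GL(V_i)$, let $s_1\geq\dots\geq s_{d_i}$ be its singular values. Put $t_{i,l}(g)=\log(s_l/s_{l+1})$, and let $L_{i,l}(g)\in\operatorname{Gr}_l(V_i)$ be the span of its first $l$ left singular directions.

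Fix $a,b\in\Gamma$. Since $s_1\cdots s_l=\|\bigwedge^lg\|$, the difference $t_{i,l}(agb)-t_{i,l}(g)$ is bounded in $g$. If $t_{i,l}(g_n)\to\infty$, the normalized operators $\bigwedge^lg_n$ accumulate only at rank one operators, whose ranges are the corresponding limits of $\bigwedge^lL_{i,l}(g_n)$. Hence the distance between $L_{i,l}(ag_nb)$ and $aL_{i,l}(g_n)$ tends to $0$.

By properness, $t(g)=\sum_{i,l}t_{i,l}(g)$ tends to infinity with $g$. For $f\in C(Y)$ put
$$\tilde f(g)=t(g)^{-1}\sum_{i,l}t_{i,l}(g)f(L_{i,l}(g)).$$
For the finitely many $g$ with $t(g)=0$, use instead evaluation at a fixed point of $Y$. The preceding remarks show that $\tilde f(agb)-\widetilde{f\circ a}(g)\to0$ as $g\to\infty$. So $f\mapsto\tilde f$ is a positive unital map $C(Y)\to S(\Gamma)$ which is equivariant modulo $c_0(\Gamma)$. A left invariant state on $S(\Gamma)$ would vanish on $c_0(\Gamma)$, and would give an invariant probability measure on $Y$. Step 1 excludes this.

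\smallskip
\emph{Step 3. Condition 1.5(ii).} Let $Z=\prod_i\mathbb P(V_i)$ and $k=\sum_i(d_i+1)$. A \emph{frame} in $\mathbb P(V_i)$ is a tuple of $d_i+1$ points in general position. The group $\PGL(V_i)$ acts properly on the open set of frames. Divide the coordinates of $Z^k$ into blocks of lengths $d_i+1$. A point whose $i$-th block projects to a frame of $\mathbb P(V_i)$, for every $i$, then has a thin neighborhood.

So it suffices to show that the projection $C_i\subset\mathbb P(V_i)$ of an invariant random nonempty closed set almost surely contains a frame. If $C_i$ contains no frame, then it lies in a finite union of proper subspaces. There is a smallest such union. Its maximal subspaces form a nonempty finite subset of $Y$, which depends on $C_i$ in a Borel and equivariant way. If this happened with positive probability, averaging the uniform measures on these finite sets would contradict Step 1.

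\smallskip
\emph{Step 4. Case (b).} By restriction of scalars we may assume that $\Gamma\subset\GL_n(\Q)$. Let $\mathbf H$ be its Zariski closure, and let $\mathbf G$ be the adjoint group of the quotient of $\mathbf H^0$ by its solvable radical. The kernel of $\mathbf H^0\to\mathbf G$ meets $\Gamma$ in a solvable normal subgroup $\Sigma$.

The group $\Sigma$ is finite. Otherwise, intersect it with a torsion free finite index normal subgroup of $\Gamma$, which exists by Selberg's lemma. The last nontrivial derived subgroup of the intersection would be infinite, abelian and normal in $\Gamma$.

The image of $\Gamma_1=\Gamma\cap\mathbf H^0$ in $\mathbf G(\Q)$ is Zariski dense and finitely generated. So it is discrete in $\mathbf G(\mathbb R)\times\prod_{p\in S}\mathbf G(\Q_p)$ for some finite set of primes $S$. By Steps 1--3, $\Gamma_1\in\cC$.

Finally, $\Gamma_1$ has finite index in $\Gamma$. Condition (i) passes to $\Gamma$, because proper proximality is a commensurability invariant ([BIP]). For (ii), replace the $\Gamma_1$-space $Z$ by the coinduced $\Gamma$-space, which has a continuous $\Gamma_1$-equivariant map onto $Z$. The preimage of a $\Gamma_1$-thin open subset of $Z^k$ is $\Gamma_1$-thin, hence $\Gamma$-thin.

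\smallskip
\emph{Step 5. Case (c).} D. Osin, K. Toyosawa and Z. Yang show in [OTY] that acylindrically hyperbolic groups are properly proximal. We check (ii). Let $\Gamma$ act acylindrically and non-elementarily on a geodesic hyperbolic space with base point $o$. Choose loxodromic elements $\gamma_1,\gamma_2,\gamma_3$ with distinct repelling points $\xi_1,\xi_2,\xi_3$. For large $n$, put $O_i=\{s\in\Gamma:(so|\xi_i)_o>n\}$. Let $Z$ be the spectrum of the unital C$^*$-subalgebra of $\ell^\infty\Gamma$ generated by the left translates of the $1_{O_i}$. We view each $O_i$ as a clopen subset of $Z$.

Suppose that $s_i,gs_i\in O_i$ for $i=1,2,3$. The triangles with vertices $s_io$ and $gs_io$ both have their centers at bounded distance from $o$, so $g$ moves $o$ a bounded distance. Comparing the geodesics $[o,s_1o]$ and $[go,gs_1o]$, we see that the same holds for a fixed point at distance $n$ from $o$ in the direction of $\xi_1$. These bounds do not depend on $n$. By acylindricity, for large $n$ there are only finitely many such $g$. Hence $O_1\times O_2\times O_3$ is thin.

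High powers of $\gamma_i$ move $(\Gamma\setminus O_i)o$ into arbitrarily small neighborhoods of the attracting point of $\gamma_i$, and that point has infinite orbit. So $Z\setminus O_i$ has arbitrarily many pairwise disjoint translates. An invariant random nonempty closed set is therefore contained in $Z\setminus O_i$ with probability zero. This proves (ii) with $k=3$. \hfill$\blacksquare$

\begin{stmt}{5.2. Corollary}
Let $\Gamma$ be a lattice as in 5.1(a), where every $\mathbf G_i$ has $k_i$-rank at least two. Then the conclusion of Theorem B holds for every free ergodic compact action of $\Gamma$, and that of Theorem A for every free ergodic profinite action. In particular, $\SL_n(\Z)\act\prod_{p\in S}\SL_n(\Z_p)$ is virtually W$^*$-superrigid for every $n\geq3$ and every nonempty set of primes $S$.
\end{stmt}

\emph{Proof.} These lattices have property (T) by Kazhdan's theorem, and belong to $\cC$ by Proposition 5.1. \hfill$\blacksquare$

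\topic{5.3. Example} Since $5$ splits in $\Q(i)$, the group $\operatorname{SU}(3)\cap\mathbb M_3(\Z[i,\frac15])$ is an $S$-arithmetic lattice in $\SL_3(\Q_5)$. Any torsion free finite index subgroup $\Gamma$ of it is dense in $\operatorname{SU}(3)$. By Theorem 4.1, the factor $L^\infty(\operatorname{SU}(3))\rtimes\Gamma$ determines the action $\Gamma\act\operatorname{SU}(3)$ up to conjugacy.

\topic{5.4. Remarks} (1). Theorems A and B do not extend to all property (T) groups, and the condition on abelian normal subgroups in 5.1(b) cannot be dropped. The following example is from [OP2]. For $n\geq3$, the property (T) group $\Gamma=\Z^n\rtimes\SL_n(\Z)$ has a free ergodic profinite action on $\Z_p^n$. The Fourier transform gives
$$L^\infty(\Z_p^n)\rtimes\Gamma\cong L^\infty(\mathbb T^n)\rtimes\big((\Z[1/p]/\Z)^n\rtimes\SL_n(\Z)\big).$$
The action on the right is free and ergodic. Its acting group is not finitely generated, so it is not virtually isomorphic to $\Gamma$.

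(2). The proof of Theorem B uses the grading in an essential way. It does not decide whether $L^\infty X$ is unique among \emph{all} Cartan subalgebras of $M$. Part 1 uses property (T) for the whole group $\Gamma$, so we also do not treat the relative property (T) setting of [I1].

\end{document}
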